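# Large-scale regularity of all orders for hypoelliptic ultraparabolic equations with random measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equations $\partial_tu=\sum X_i(a_{ij}X_ju)+X_0u$ on a homogeneous group of homogeneous dimension $D$. The measurable coefficients are stationary and have a finite range of dependence. We prove that above a random radius, weak solutions satisfy the same interior estimates of every order as solutions of a constant coefficient equation. Liouville theorems of every order follow. The homogenization error is $O(\varepsilon)$, the fluctuations are asymptotically Gaussian at the scale $\varepsilon^{D/2}$, and the mean solution has an expansion to all orders.

*Keywords:* hypoelliptic, ultraparabolic equations, large-scale regularity, stochastic homogenization

## 1 Introduction

This paper concerns the equations
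$$L_Au\equiv\sum_{i,j=1}^{m}X_i\big(a_{ij}(x,t)X_ju\big)+X_0u-\partial_tu=0,\qquad z=(x,t)\in\mathbb R^{N+1},\tag{1.1}$$
where $X_0,\dots,X_m$ are smooth vector fields on $\mathbb R^N$. The main examples are the kinetic Fokker–Planck equation, Kolmogorov equations of higher step, and heat equations on Carnot groups.

Wang and Zhang [22] proved that weak solutions are Hölder continuous when the fields come from a homogeneous group and $A=(a_{ij})$ is only measurable. Later work gave the kinetic Harnack inequality [18], treated more general fields [10], and reached the kinetic equation in non-divergence form [19]. These estimates carry a small Hölder exponent, which is unavoidable since (1.1) includes the uniformly parabolic equations. They do not say how regular solutions are for a typical rough $A$.

For elliptic equations this question is answered by the large-scale regularity theory of Avellaneda and Lin [5], Armstrong and Smart [4], Armstrong, Kuusi and Mourrat [3], and Gloria and Otto [17]. Uniformly parabolic equations are treated by Armstrong, Bordas and Mourrat [2] and by Geng and Xu [16]. Less is known for degenerate operators. There is a periodic theory on nilpotent groups [1], [6], and qualitative stochastic homogenization of Hamilton–Jacobi equations on Carnot groups [11]. Gaddy [15] proved large-scale regularity for the periodic kinetic equation in the diffusive scaling, where the limit is not degenerate. We know of no quantitative theory for degenerate equations (1.1) with random coefficients. We give one here for the whole class of [22].

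Write $Y=X_0-\partial_t$, $Xu=(X_1u,\dots,X_mu)$ and $\operatorname{div}F=\sum X_iF_i$. Our hypotheses are the following.

**[H1]** $A$ is real and measurable, with $|A|\le\lambda$ and $A\xi\cdot\xi\ge\lambda^{-1}|\xi|^2$ for some $\lambda>1$. It need not be symmetric.

**[H2]** There is a homogeneous group $G=(\mathbb R^{N+1},\circ,\delta_r)$ with $\delta_r(x,t)=(r^{\alpha_1}x_1,\dots,r^{\alpha_N}x_N,r^2t)$ and positive integers $\alpha_i$. The fields $X_1,\dots,X_m$ are left invariant of degree one, and $Y$ is left invariant of degree two.

**[H3]** $X_1,\dots,X_m,Y$ satisfy Hörmander's rank condition.

Put $D=\sum\alpha_i+2\ge3$. Fix a symmetric subadditive homogeneous norm $|z|$, which exists by [20], and use the distance $|y^{-1}z|$. Let $B_r(z)$ be its balls, $B_r=B_r(0)$ and $B_r^-=B_r\cap\{t<0\}$. Let $\mathcal F(U)$ be the $\sigma$-algebra generated by $A|_U$.

**[H4]** $A$ is a random field whose law is invariant under left translations. The $\sigma$-algebras $\mathcal F(U)$ and $\mathcal F(U')$ are independent when $\operatorname{dist}(U,U')\ge1$.

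For example, $A$ may take one value on the union of the balls of radius $1/3$ about the points of a Poisson process, and another value elsewhere.

A *weak solution* is a distributional solution with $u,Xu\in L^2_{\rm loc}$. We use the norms
$$\|u\|_U=\Big(\frac1{|U|}\int_U|u|^2\Big)^{1/2},\qquad \|\xi\|_{[s]}=\inf\{c>0:\ \mathbb E\exp(|\xi/c|^s)\le2\}.$$
Lemma 3.2 constructs a deterministic constant matrix $\bar A$ with positive definite symmetric part. Let $\mathcal P_k$ be the space of polynomials $P$ of homogeneous degree at most $k$ with $L_{\bar A}P=0$.

**Theorem 1.1.** *Assume [H1]–[H4] and let $1\le s<D$. There are $\gamma\in(0,1)$ and a random radius $r_*\ge1$ with $\|r_*\|_{[s]}\le C$ such that, almost surely, the following hold for every $k\ge0$.*

*(i) There is a linear map $P\mapsto u_P$ from $\mathcal P_k$ to weak solutions of (1.1) on $G$ such that*
$$\|u_P-P\|_{B_r}\le Cr^{-\gamma}\|P\|_{B_r}\qquad(r\ge r_*).$$

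*(ii) For every weak solution $u$ in $B_R^-$ with $R\ge r_*$ there is $P\in\mathcal P_k$ such that*
$$\|u-u_P\|_{B_r^-}\le C(r/R)^{k+1}\|u\|_{B_R^-}\qquad(r_*\le r\le R).$$

*(iii) The weak solutions in $\{t<0\}$ with $\|u\|_{B_R^-}=o(R^{k+1})$ are exactly the $u_P$ with $P\in\mathcal P_k$. They form a space of dimension $\dim\mathcal P_k$.*

For $k=0$, part (ii) and the energy inequality give the Lipschitz estimate
$$\|Xu\|_{B_r^-}\le CR^{-1}\|u\|_{B_R^-}\qquad(r_*\le r\le R/2).$$
Below the radius $r_*$ we claim nothing beyond the known Hölder estimates.

The second theorem describes the limit of rapid oscillation. Put $A^\varepsilon=A\circ\delta_{1/\varepsilon}$ for $0<\varepsilon\le1$, and $2^*=2D/(D-2)$. For $f\in C_c^\infty(G;\mathbb R^m)$, let $u_\varepsilon$ and $u_0$ solve
$$L_{A^\varepsilon}u_\varepsilon=\operatorname{div}f,\qquad L_{\bar A}u_0=\operatorname{div}f$$
in the energy class, that is, with $\|u\|_{2^*}+\|Xu\|_2<\infty$.

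**Theorem 1.2.** *Assume [H1]–[H4].*

*(i) $\big\|\,\|u_\varepsilon-u_0\|_{B_1}\big\|_{[2]}\le C\varepsilon$.*

*(ii) For $g\in C_c^\infty(G;\mathbb R^m)$, the variables $\varepsilon^{-D/2}\int g\cdot(Xu_\varepsilon-\mathbb EXu_\varepsilon)$ are bounded in $\|\cdot\|_{[s]}$ for each $1<s<2$. As $\varepsilon\to0$ they converge in law to a centred Gaussian variable.*

*(iii) There are deterministic $u_1,u_2,\dots$ such that, for every $k$, $\mathbb Eu_\varepsilon=\sum_{i\le k}\varepsilon^iu_i+O(\varepsilon^{k+1})$ in the energy class.*

The exponent $D/2$ is sharp (Remark 3.1). For the kinetic equation with $d$ velocity variables it equals $2d+1$. Part (iii) is special to evolution equations: for elliptic equations in $\mathbb R^d$ the corresponding expansion is expected to stop at order $2d$, see [12].

The usual tools of quantitative homogenization are exact subdivisions into cubes, Fourier analysis and flux correctors, and they adapt poorly to (1.1). We instead write the equation as a random perturbation of one singular integral and restore its kernel scale by scale. An exact identity (Lemma 3.3) shows that each step is linear up to a quadratic error. This gives the sharp rates first, and regularity follows from them.

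Several ideas are borrowed. Expansions around a singular integral appear in Conlon and Naddaf [9]. The averaged operator of Lemma 3.1 is the one studied by Bourgain [8] after Sigal. Independence in time is a familiar simplification for random walks in dynamic environments [7]. Lemma 3.3 plays the role of additivity in [3], and the final induction on the degree is taken from [2], [3].

## 2 Some Preliminary and Known Results

Constants are deterministic. They may depend on the fields, on $\lambda$ and $\bar A$, and on fixed parameters such as $s,k,\eta,f,g$.

Replace $X_j$ by $\lambda^{3/2}X_j$ for $1\le j\le m$, and $A$ by $\lambda^{-3}A$. We may then assume
$$A=\mathrm{Id}-b,\qquad |b|\le\theta:=(1-\lambda^{-4})^{1/2}<1 .$$

Lebesgue measure is bi-invariant, and $t$ is additive under the group law. Put $n=N+1$. Let $Z_1,\dots,Z_n$ be a homogeneous basis of left invariant fields, and let $\tilde Z_a$ be the corresponding right invariant fields. For a word $I$, let $|I|$ be its length and $\langle I\rangle$ the degree of $Z^I$.

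With $F*\kappa(z)=\int F(y)\kappa(y^{-1}z)\,dy$ we have $Z(F*\kappa)=F*Z\kappa$ and $(ZF)*\kappa=F*\tilde Z\kappa$. Each $\tilde Z^I$ is a combination, with polynomial coefficients, of the $Z^J$ with $|J|\le|I|$. See [14, Ch. 1] for these facts.

Let $H^\infty$ be the space of functions with all $Z^IF\in L^2$. A bounded operator on $L^2$ is called *invariant* if it commutes with left translations.

The skew part of a constant matrix $a$ only adds commutators $[X_i,X_j]$ to the drift of $L_a$. Thus the theorems of Hörmander [21] and Folland [13, §§1–2] give the following.

**Lemma 2.1.** *Let $a$ be a constant real matrix with positive definite symmetric part. Then $L_a$ is hypoelliptic. It has a fundamental solution which is smooth off $0$ and homogeneous of degree $2-D$. Convolution with it, denoted $\mathcal G_a$, is a two-sided inverse of $L_a$ on compactly supported distributions.*

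*The operators $\mathcal J_a=\mathcal G_a\operatorname{div}:L^2\to L^{2^*}$ and $K_a=X\mathcal J_a:L^2\to L^2$ are bounded. Their kernels are smooth off $0$ and homogeneous of degrees $1-D$ and $-D$.*

We omit the index when $a=\mathrm{Id}$, and write $\kappa$ for the kernel of $K$. Four consequences will be used.

First, multiplying $L_{\rm Id}u=\operatorname{div}F$ by $\bar u$ gives $\|K\|\le1$.

Second, let $u=\mathcal G\psi$ with $\psi\in C_c^\infty(\{t>\tau\})$. Multiply the equation by $\omega(t)u$, where $\omega$ is bounded, nonincreasing and zero for $t\ge\tau$. We obtain $\int\omega|Xu|^2+\frac12\int|\omega'|u^2=0$. So $\mathcal G,\mathcal J,K$ are *causal*: their kernels are supported in $\{t\ge0\}$. In both computations the terms at infinity vanish because $D>2$.

Third, $K_a$ maps $H^\infty$ continuously into itself. Indeed, convolution with a compactly supported distribution does so, and every derivative $Z^I$, $|I|\ge1$, of the rest of the kernel is integrable.

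Fourth, interior estimates and scaling show that a solution of $L_{\rm Id}u=0$ in $L^{2^*}$ vanishes. Hence $L_Au=\operatorname{div}f$ has a unique solution in the energy class, namely
$$u=\mathcal J(f+TKf),\qquad Xu=Kf+KTKf,\qquad T=b(1-Kb)^{-1}.\tag{2.1}$$

**Lemma 2.2.** *If $u$ is a weak solution in $B_R$ and $\sigma<1$, then $\|Xu\|_{B_{\sigma R}}\le C_\sigma R^{-1}\|u\|_{B_R}$. The same holds for the half balls $B^-$.*

*Proof.* Mollification on the left commutes with $X$ and $Y$. This justifies the test function $\varphi^2\omega(t)u$, where $\varphi$ is a cut-off. For balls take $\omega=1$. For half balls take $\omega$ nonincreasing and zero near $t=0$. The term containing $\omega'$ has the favourable sign. ∎

Test functions at scale $r$ are measured by
$$\|f\|_{(r)}=\max_{|I|\le2n}\ \sup_z\ r^{\langle I\rangle}(1+|z|/r)^D\big(|Z^If|+|\tilde Z^If|\big)(z).$$
Note that $\|Kf\|_{(1)}$ and $\|K^*f\|_{(1)}$ are finite for $f\in C_c^\infty$.

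**Lemma 2.3.** *Let $S$ be invariant with $\|S\|\le C$, and let $\|f\|_{(r)}\le1$. Then $\|Sf\|_2\le Cr^{D/2}$ and $\|Sf\|_\infty\le C$. If $\|Sf\|_2\le\mu r^{D/2}$, then $\|Sf\|_\infty\le C\mu^{1/2}$.*

*Proof.* Since $S$ commutes with $\tilde Z^J$, we have $\|\tilde Z^JSf\|_2\le Cr^{D/2-\langle J\rangle}$ for $|J|\le2n$. The Sobolev inequality near $0$, right translation and dilation give
$$\|F\|_\infty\le C\sum_{|J|\le n}r^{\langle J\rangle-D/2}\|\tilde Z^JF\|_2 .$$
For the last assertion use also $\|\tilde Z^JF\|_2^2\le\|F\|_2\|(\tilde Z^J)^*\tilde Z^JF\|_2$. ∎

We next truncate kernels with almost no increase of the operator norm.

**Lemma 2.4.** *There is $\chi\in C_c^\infty(B_1)$, equal to $1$ near $0$, with the following property. Multiplying the kernel of an invariant operator by $\chi_\ell=\chi\circ\delta_{1/\ell}$ increases its norm by a factor at most $\theta^{-1/4}$. The same is true of a suitable factor $\omega(t)$, where $\omega\in C_c^\infty(\mathbb R)$ equals $1$ on any prescribed bounded interval.*

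*Proof.* Let $\alpha=1_{B_{1/4}}/|B_{1/4}|$. Let $\beta$ be smooth with $1_{B_{1/4+\tau}}\le\beta\le1_{B_{1/4+2\tau}}$, and put $\chi(z)=\int\alpha(y)\beta(yz)\,dy$. Then
$$\chi(z'^{-1}z)=\int\alpha(yz')\beta(yz)\,dy,$$
so $S$ is replaced by $\int\beta(y\,\cdot)\,S\,\alpha(y\,\cdot)\,dy$. By Cauchy–Schwarz its norm is at most $\|\alpha\|_2\|\beta\|_2\|S\|\le(1+8\tau)^{D/2}\|S\|$. Take $\tau$ small. For $\omega$, use the same construction on $\mathbb R$ with long intervals. ∎

Let $K_\ell$ have kernel $\chi_\ell\kappa$, and put $K_\infty=K$. For $\ell\le\Lambda\le\infty$ and $\Delta=K_\Lambda-K_\ell$ we have
$$\|Z^I\Delta Z^J\|\le C\ell^{-\langle I\rangle-\langle J\rangle}.\tag{2.2}$$
For empty words this is Lemma 2.4. Otherwise the kernel vanishes on $B_{c\ell}$ and is $O(|z|^{-D-\langle I\rangle-\langle J\rangle})$, so it is integrable with the stated bound.

A high power $\mathcal E$ of $\sum Z_a^2$ is elliptic, and has a parametrix $\mathcal E\phi_1=\delta_0-\phi_0$ with $\phi_0,\phi_1\in C_c^{2n}(B_1)$. Put $\Pi F=(F*\phi_0,F*\phi_1)$ and $\mathcal D(F_0,F_1)=F_0+\mathcal EF_1$. Let $\Pi_\ell,\mathcal D_\ell$ be their dilates to scale $\ell$. Then $\mathcal D_\ell\Pi_\ell=1$, and (2.2) gives
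$$\Delta=\Pi_\ell^*\hat\Delta\Pi_\ell,\qquad\hat\Delta=\mathcal D_\ell^*\Delta\mathcal D_\ell,\qquad\|\hat\Delta\|\le C.\tag{2.3}$$
Thus $\Delta$ sees only smooth averages at scale $\ell$.

Finally we recall two standard inequalities. For independent centred variables and $1<s\le2$,
$$\Big\|\sum\xi_i\Big\|_{[s]}\le C\Big(\sum\|\xi_i\|_{[s]}^2\Big)^{1/2}.\tag{2.4}$$
If $|\xi'|\le C$, $1<s<2$ and $\alpha=2/s-1$, then $|\xi'|\le C|\xi'|^\alpha$, and Hölder's inequality gives
$$\|\xi\xi'\|_{[s]}\le C\|\xi\|_{[2]}\|\xi'\|_{[2]}^\alpha.\tag{2.5}$$

## 3 Proof of the Main Theorems

We treat in turn the mean, the fluctuations and the regularity. Put $\vartheta=\theta^{1/2}$. For $1\le\Lambda\le\infty$ define
$$T_\Lambda=b(1-K_\Lambda b)^{-1}=\sum_{j\ge0}b(K_\Lambda b)^j,\qquad\bar T_\Lambda=\mathbb ET_\Lambda,\qquad V_\Lambda=T_\Lambda-\bar T_\Lambda .$$
The $j$-th term has norm at most $\vartheta^j$, and $\bar T_\Lambda$ is invariant by [H4]. The index $\Lambda=\infty$ is omitted. A superscript $\varepsilon$ denotes the rescaled operator $S^\varepsilon h=(S(h\circ\delta_\varepsilon))\circ\delta_{1/\varepsilon}$.

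Lemmas 3.1 and 3.3–3.8 allow complex $b$ with $|b|\le\theta$. Their constants do not depend on the law of $b$.

### The averaged equation

On $L^2(\Omega\times G)$ put $\mathbb E^\perp=1-\mathbb E$. For deterministic $h$ define
$$M_\Lambda h=\sum_{j\ge0}\mathbb E\,b(K_\Lambda\mathbb E^\perp b)^jh .$$

**Lemma 3.1.** *The operator $M_\Lambda$ is invariant, $\|M_\Lambda\|\le\theta$, and $\bar T_\Lambda=M_\Lambda(1-K_\Lambda M_\Lambda)^{-1}$. For $\ell\le\Lambda$, the inverse of $1+\bar T_\Lambda(K_\Lambda-K_\ell)$ is bounded by $C$.*

*Proof.* We omit $\Lambda$ from $M$. Invariance follows from [H4]. Let $F=h+K_\Lambda\mathbb E^\perp bF$, so that $Mh=\mathbb EbF$. By orthogonality,
$$\|Mh\|^2=\|bF\|^2-\|\mathbb E^\perp bF\|^2\le\theta^2\|h\|^2+(\theta^2\|K_\Lambda\|^2-1)\|\mathbb E^\perp bF\|^2\le\theta^2\|h\|^2 .$$
If $F=f+K_\Lambda bF$ and $h=\mathbb EF$, then $F=h+K_\Lambda\mathbb E^\perp bF$. Hence $\bar T_\Lambda f=Mh$ and $h=f+K_\Lambda Mh$, which is the formula for $\bar T_\Lambda$. It implies
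$$1+\bar T_\Lambda(K_\Lambda-K_\ell)=(1-MK_\Lambda)^{-1}(1-MK_\ell).\qquad∎$$

**Lemma 3.2.** *For $h\in H^\infty$, the map $\varepsilon\mapsto M^\varepsilon h\in L^2$ extends smoothly to $[0,1]$. Each of its derivatives is bounded by finitely many seminorms of $h$. Its Taylor coefficients at $0$ are $\mathcal M_dh$, where $\mathcal M_d$ is a left invariant differential operator. The operator $\mathcal M_0$ is a constant real matrix $\bar b$ with $|\bar b|\le\theta$. The adjoint $M^*$ has the same properties.*

*Proof.* Choose $t_0$ so that $\{t<\tau-t_0\}$ and $\{t>\tau\}$ are at distance at least $1$. Take $\omega$ from Lemma 2.4, equal to $1$ on $[0,t_0+1]$. Write $K=K^\circ+K'$, where $K^\circ$ has kernel $\omega(t)\kappa$.

We claim that $K$ may be replaced by $K^\circ$ in every term of $M$. Test such a term against a deterministic function. By telescoping, it suffices to consider expressions $\mathbb E\langle F',K'F\rangle$, where $F$ is centred and the remaining factors are $b$, $\mathbb E^\perp$, $K$ or $K^\circ$.

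By causality, for every $\tau$ the restriction of $F$ to $\{t<\tau\}$ is $\mathcal F(\{t<\tau\})$-measurable. The field $F'$ is built from the adjoint factors, so its restriction to $\{t>\tau\}$ is $\mathcal F(\{t>\tau\})$-measurable. The kernel of $K'$ is supported in $\{t\ge t_0+1\}$. On each slab $\{\tau<t<\tau+1\}$ the field $K'F$ is therefore centred and independent of $F'$. The expression vanishes, and the claim follows.

The kernel $\kappa$ is homogeneous, smooth off $0$ and zero for $t<0$. Hence $|\kappa|\le C_\nu|z|^{-D}(|t|/|z|^2)^\nu$ for all $\nu$, and $\omega(t)\kappa$ decays faster than any power.

Multiply this kernel by $\chi_R$ and keep the first $R$ terms of the series for $M$. By Lemma 2.4 we obtain an invariant operator within $C_\nu R^{-\nu}$ of $M$, for every $\nu$. It enlarges supports by at most $R^2$. Apply Lemma 2.3 to the differences of these approximations for dyadic $R$, after cutting off $h$ to a ball of radius $CR^2$. This gives, for every $\nu$,
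$$|Mh(0)|\le C_\nu\max_{|J|\le2n}\ \sup_y\,(1+|y|)^{-\nu}|\tilde Z^Jh(y)| .$$
So $\mathsf m:h\mapsto Mh(0)$ is a rapidly decreasing distribution, and
$$M^\varepsilon h(z)=\mathsf m\big[y\mapsto h(z\circ\delta_\varepsilon y)\big].$$

For $h\in H^\infty$, the map $(\varepsilon,y)\mapsto h(\cdot\circ\delta_\varepsilon y)\in L^2$ is smooth, and its derivatives grow polynomially in $y$. This proves the smoothness in $\varepsilon$ and identifies the Taylor coefficients. The bound on $\bar b$ follows from $\|M^\varepsilon\|\le\theta$. The same approximations apply to $M^*$. ∎

We define $\bar A=\mathrm{Id}-\bar b$ and $T_{\rm hom}=\bar b(1-K\bar b)^{-1}$. By uniqueness in (2.1), $(1-K\bar b)^{-1}=1+K_{\bar A}\bar b$, and this operator preserves $H^\infty$. Moreover
$$\bar T^\varepsilon-T_{\rm hom}=(1-M^\varepsilon K)^{-1}(M^\varepsilon-\bar b)(1-K\bar b)^{-1}.$$
Therefore
$$\|(\bar T^\varepsilon-T_{\rm hom})h\|_2\le C_h\,\varepsilon,\tag{3.1}$$
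where $C_h$ is a continuous seminorm of $h\in H^\infty$. The same holds for the adjoints.

### Fluctuations

The quantity to be estimated is
$$\Phi(r)=\sup\Big\{r^{-D}\|\langle g,V_\Lambda f\rangle\|_{[2]}:\ \Lambda\ge r,\ \|f\|_{(r)}\le1,\ \|g\|_{(r)}\le1\Big\}.$$
Clearly $\Phi\le C$. Fix $1\le r\le\Lambda\le\infty$ and such $f,g$. Put $p=\bar T_\Lambda f$ and $q=\bar T_\Lambda^*g$. For $1\le\ell\le\Lambda$ define
$$f_\ell=f+(K_\Lambda-K_\ell)p,\qquad g_\ell=g+(K_\Lambda-K_\ell)^*q,$$
$$\rho_\ell=T_\ell f_\ell-p,\qquad\sigma_\ell=T_\ell^*g_\ell-q .$$
The functions $f_\ell$ and $g_\ell$ are deterministic.

**Lemma 3.3.** *Let $\ell\le\ell'\le\Lambda$ and $\Delta=K_{\ell'}-K_\ell$. Then $\rho_{\ell'}=(1+T_{\ell'}\Delta)\rho_\ell$, and*
$$\langle g_{\ell'},T_{\ell'}f_{\ell'}\rangle=\langle g_\ell,T_\ell f_\ell\rangle-\langle q,\Delta p\rangle+\mathcal R(\ell,\ell'),\tag{3.2}$$
*where $\mathcal R(\ell,\ell')=\langle\sigma_\ell,(\Delta+\Delta T_{\ell'}\Delta)\rho_\ell\rangle$.*

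*Proof.* We have $f_{\ell'}=f_\ell-\Delta p=(1-\Delta T_\ell)f_\ell+\Delta\rho_\ell$. The resolvent identity reads $T_{\ell'}(1-\Delta T_\ell)=T_\ell$. Hence
$$T_{\ell'}f_{\ell'}=T_\ell f_\ell+T_{\ell'}\Delta\rho_\ell ,$$
which is the first assertion. Likewise $T_{\ell'}^*g_{\ell'}=q+\sigma_\ell+T_{\ell'}^*\Delta^*\sigma_\ell$. The left side of (3.2) is therefore
$$\langle g_\ell,T_\ell f_\ell\rangle-\langle q,\Delta(p+\rho_\ell)\rangle+\langle q+\sigma_\ell,\Delta\rho_\ell\rangle+\langle\sigma_\ell,\Delta T_{\ell'}\Delta\rho_\ell\rangle .\qquad∎$$

Now fix $\ell\ge1$ and write $\Pi=\Pi_\ell$. For a function $\varphi$ and a function $a\ge0$ set
$$\{\varphi\}(z)=\max_{|I|\le2n}\ \sup_{B_\ell(z)}\ell^{\langle I\rangle}|Z^I\varphi|,\qquad a^\sharp(z)=\ell^{-D}\int\Big(1+\frac{|y^{-1}z|}{\ell}\Big)^{-2D}a(y)\,dy .$$
The map $a\mapsto a^\sharp$ is bounded on $L^2$ and $L^\infty$, and $a^{\sharp\sharp}\le Ca^\sharp$.

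The operator $b(K_\ell b)^j$ enlarges supports by at most $j\ell$. Hence, for $i\ge0$,
$$\Big\|\sum_{j\ge i}b(K_\ell b)^jF\Big\|_{B_\ell(z)}\le Ce^{-ci}\big(\|F\|_{B_\ell(\cdot)}\big)^\sharp(z).\tag{3.3}$$
The first $i$ terms, observed on $B_\ell(z)$, involve $b$ only in $B_{Ci\ell}(z)$. The same holds with $K_{2\ell}$, and for means and adjoints.

Let $w\ge0$ be deterministic. We call a random field $U$ *local with weight $w$* if $|U|\le Cw$ and, for every $i\ge1$, there is a field $U^{(i)}$ such that
$$U^{(i)}(z)\ \text{is}\ \mathcal F(B_{Ci\ell}(z))\text{-measurable},\qquad|U-U^{(i)}|\le Ce^{-ci}w .$$
Below, $U^{(i)}$ is always obtained by cutting the series for $T_\ell$, $\bar T_\ell$, $T_{2\ell}$ after $i$ terms, and locality follows from (3.3).

**Lemma 3.4.** *Let $1<s\le2$, $0<\eta<1$ and $0<\mu\le1$. Suppose that $U$ is local with weight $w\in L^1\cap L^2$, and that $\|U(z)\|_{[s]}\le C\mu w(z)$. Then*
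$$\Big\|\int(U-\mathbb EU)\Big\|_{[s]}\le C\mu^{1-\eta}\ell^{D/2}\|w\|_2 .$$

*Proof.* Partition $G$ into cells contained in the balls $B_\ell(z_k)$, where the points $z_k$ are $\ell$-separated. The integrals $w_k$ of $w$ over the cells satisfy $\sum w_k^2\le C\ell^D\|w\|_2^2$.

Choose $i_0\approx1+|\log\mu|$ with $e^{-ci_0}\le\mu$, and write
$$U=U^{(i_0)}+\sum_{i\ge i_0}(U^{(i+1)}-U^{(i)}).$$
The cell integrals of the first term have norm at most $C\mu w_k$. Those of the $i$-th difference have norm at most $Ce^{-ci}w_k$. By [H4], the cell integrals at level $i$ split into $Ci^D$ families, each consisting of independent variables. Thus (2.4) gives the bound
$$C\Big(i_0^D\mu+\sum_{i\ge i_0}i^De^{-ci}\Big)\ell^{D/2}\|w\|_2 .\qquad∎$$

In the next two lemmas $0<\eta<1$, and $\mu\in(0,1]$ is any number with $\Phi(\ell)^{1-\eta}\le C\mu$.

**Lemma 3.5.** *Let $\varphi$ and $\psi_z$, $z\in G$, be deterministic, with $\psi_z$ supported in $B_\ell(z)$. Then $U(z)=\ell^{-D}\langle\psi_z,V_\ell\varphi\rangle$ is local with weight $w(z)=\{\psi_z\}(z)\{\varphi\}^\sharp(z)$, and $\|U(z)\|_{[2]}\le C\mu w(z)$.*

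*In particular this applies to $\Pi V_\ell\varphi$, with $w=\{\varphi\}^\sharp$. The same holds for $V_\ell^*$.*

*Proof.* Locality is (3.3). Take a smooth $\pi\ge0$ supported in $B_1$ with integral one, and put $\pi_y(z)=\pi(\delta_{1/\ell}(y^{-1}z))$. Then $\varphi=\ell^{-D}\int\pi_y\varphi\,dy$.

Put $d=|y^{-1}z|/\ell$ and $m_y=\{\psi_z\}(z)\{\varphi\}(y)$. The variable $\ell^{-D}\langle\psi_z,V_\ell(\pi_y\varphi)\rangle$ is always bounded by $Ce^{-cd}m_y$. Translating $z$ to $0$ and using the definition of $\Phi$, we see that its $[2]$-norm is also at most $C(1+d)^C\Phi(\ell)m_y$. A weighted geometric mean of the two bounds is at most $C\mu(1+d)^{-2D}m_y$. Integrate in $y$. ∎

**Lemma 3.6.** *Let $\ell\le r$, and put $\bar\rho=\mathbb E\rho_\ell$. Then*
$$\|\{f_\ell\}\|_\infty\le C,\qquad\|\{f_\ell\}\|_2\le Cr^{D/2},\tag{3.4}$$
$$\|\bar\rho\|_2\le C\mu r^{D/2},\qquad\|\bar\rho\|_\infty\le C\mu^{1/2},\tag{3.5}$$
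$$\big\|\,\|\Pi\rho_\ell\|_2\big\|_{[2]}+\big\|\,\|\Pi V_\Lambda f\|_2\big\|_{[2]}\le C\mu r^{D/2}.\tag{3.6}$$
*The corresponding estimates hold for $g_\ell$ and $\sigma_\ell$.*

*Proof.* Put $\Delta=K_\Lambda-K_\ell$. By (2.2), the operators $\ell^{\langle I\rangle}Z^I\Delta\bar T_\Lambda$ are invariant and bounded by $C$. Lemma 2.3 and the Sobolev inequality on balls of radius $2\ell$ give (3.4).

Since $\|\,|\xi|^2\|_{[1]}=\|\xi\|_{[2]}^2$, Lemma 3.5 and the triangle inequality yield
$$\big\|\,\|\Pi V_\ell f_\ell\|_2\big\|_{[2]}\le C\mu r^{D/2}.\tag{3.7}$$
We have $\rho_\ell=V_\ell f_\ell+\bar\rho$, and Lemma 3.3 gives $V_\Lambda f=(1+T_\Lambda\Delta)\rho_\ell$. Taking expectations,
$$(1+\bar T_\Lambda\Delta)\bar\rho=-\mathbb E\,[T_\Lambda\Delta V_\ell f_\ell].$$
Lemma 3.1, (2.3) and (3.7) give the first bound in (3.5). The map $f\mapsto\bar\rho$ is invariant and bounded, so Lemma 2.3 gives the second. Finally, (3.6) follows from (3.7), (3.5), (2.3) and the formula for $V_\Lambda f$. ∎

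Write $g_\ell=\ell^{-D}\int\pi_zg_\ell\,dz$ and apply Lemmas 3.5 and 3.4 with the weight $\{g_\ell\}\{f_\ell\}^\sharp$. By (3.4), this gives
$$\|\langle g_\ell,V_\ell f_\ell\rangle\|_{[2]}\le C\mu^{1-\eta}\ell^{D/2}r^{D/2}.\tag{3.8}$$

**Lemma 3.7.** *For every $\beta<D/2$ we have $\Phi(r)\le Cr^{-\beta}$.*

*Proof.* We first show that, for $1\le\ell\le r$ and $0<\eta<1$,
$$\Phi(r)\le C\big[(\ell/r)^{D/2}\Phi(\ell)^{1-\eta}+\Phi(\ell)^{2-\eta}\big].\tag{3.9}$$
Use (3.2) with $\ell'=\Lambda$, so that $f_{\ell'}=f$ and $g_{\ell'}=g$. The fluctuation of the first term on the right is bounded by (3.8), and the second term is deterministic. By (2.3) and (3.5),
$$|\mathcal R(\ell,\Lambda)|\le C\big(\|\Pi V_\ell f_\ell\|_2^2+\|\Pi V_\ell^*g_\ell\|_2^2+\mu^2r^D\big).$$

The field $|\Pi V_\ell f_\ell|^2$ is local with weight $w=(\{f_\ell\}^\sharp)^2$. Its $[2]$-norm is at most $C\mu w$, and its mean is at most $C\mu^2w$. Moreover $\|w\|_1\le Cr^D$ and $\|w\|_2\le Cr^{D/2}$. The same holds for $g_\ell$. Lemma 3.4 therefore gives
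$$\|\mathcal R(\ell,\Lambda)\|_{[2]}\le C\big(\mu^2r^D+\mu^{1-\eta}\ell^{D/2}r^{D/2}\big).$$
This proves (3.9), after renaming $\eta$.

To start the iteration we use analyticity. Replace $b$ by $\zeta b$ with complex $|\zeta|\le1$. The corresponding $\Phi_\zeta$ satisfies (3.9) with the same constant, and $\Phi_\zeta\le C|\zeta|$.

Take $\eta=1/4$ and $r=\ell^{3/2}$. If $\Phi_\zeta(\ell)\le\ell^{-1/2}$, then
$$\Phi_\zeta(r)\le C\ell^{-7/8}\le r^{-1/2},$$
provided that $\ell$ is at least some constant $\ell_0>1$. For $|\zeta|\le\zeta_0$ with $\zeta_0$ small, the hypothesis holds on $[\ell_0,\ell_0^{3/2}]$. So it holds for all $\ell\ge\ell_0$.

The variable $r^{-D}\langle g,V_\Lambda f\rangle$ is a power series in $\zeta$. Its $j$-th coefficient has $[2]$-norm at most $C\vartheta^j$. By Cauchy's estimate, that norm is also at most $C\zeta_0^{-j}r^{-1/2}$. Summing the smaller of these bounds at $\zeta=1$ gives $\Phi(r)\le Cr^{-\beta}$ for some $\beta>0$.

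Finally take $\ell=r^{2/3}$ in (3.9). An exponent $\beta$ can then be replaced by any exponent below $\min\{D/6+2\beta/3,\ 4\beta/3\}$. Iteration reaches every exponent below $D/2$. ∎

From now on we take $\mu=\ell^{-\beta}$, with $\beta<D/2$ as close to $D/2$ as needed.

**Lemma 3.8.** *Let $\Lambda=\infty$ and $1<s<2$. There is $c>0$ such that, for dyadic $\ell$ with $1\le\ell\le r$,*
$$\|\langle g,Vf\rangle-\langle g_\ell,V_\ell f_\ell\rangle\|_{[s]}\le C\ell^{-c}r^{D/2}.$$
*In particular, $\|\langle g,Vf\rangle\|_{[s]}\le Cr^{D/2}$.*

*Proof.* Let $\ell_*$ be the largest dyadic number not exceeding $r$. By (3.2), the difference is the centred version of
$$\sum_{\ell\le\ell'<\ell_*}\mathcal R(\ell',2\ell')+\mathcal R(\ell_*,\infty),$$
where $\ell'$ is dyadic. Put $\alpha=2/s-1$. By (2.3), (3.6) and (2.5), the last term has $[s]$-norm at most $Cr^{D-\beta(1+\alpha)}\le Cr^{D/2-c}$.

Consider one of the other terms, and call its scale $\ell$ again. By (2.3), $\mathcal R(\ell,2\ell)=\int U$, where
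$$U=\overline{\Pi\sigma_\ell}\cdot\mathcal N\,\Pi\rho_\ell,\qquad\mathcal N=\hat\Delta+\hat\Delta\Pi T_{2\ell}\Pi^*\hat\Delta .$$
Here the kernel of $\hat\Delta$ is bounded by $C\ell^{-D}$ and supported in $B_{2\ell}$. Thus (3.3) gives $|\mathcal NF|\le C|F|^\sharp$. Introduce the weights
$$a=\big(\{f_\ell\}+\mu^{-1/2}|\mathbb E\rho_\ell|\big)^\sharp,\qquad a'=\big(\{g_\ell\}+\mu^{-1}|\mathbb E\sigma_\ell|\big)^\sharp .$$
Lemma 3.6 shows that $\|a\|_\infty\le C$ and $\|a\|_2+\|a'\|_2\le Cr^{D/2}$.

By Lemma 3.5, the field $\mathcal N\Pi\rho_\ell$ is local with weight $a$ and has $[2]$-norm at most $C\mu^{1/2}a$. The field $\Pi\sigma_\ell$ is local with weight $a'$ and has $[2]$-norm at most $C\mu a'$. So $U$ is local with weight $aa'$, and (2.5) gives $\|U\|_{[s]}\le C\mu^{1+\alpha/2}aa'$. By Lemma 3.4,
$$\|\mathcal R(\ell,2\ell)-\mathbb E\mathcal R(\ell,2\ell)\|_{[s]}\le C\ell^{D/2-\beta(1+\alpha/2)(1-\eta)}\,r^{D/2}.$$
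The exponent of $\ell$ is negative when $\beta$ is close to $D/2$ and $\eta$ is small. Summing proves the first assertion. The second follows by taking $\ell=1$ and using (3.8). ∎

**Proof of Theorem 1.2.**

*Part (iii).* By (2.1) and Lemma 3.1,
$$\mathbb Eu_\varepsilon=\mathcal J(f+M^\varepsilon X\,\mathbb Eu_\varepsilon).$$
Define $u_i=\mathcal J_{\bar A}\sum_{d=1}^i\mathcal M_dXu_{i-d}$ for $i\ge1$. By induction $Xu_i\in H^\infty$. By Lemma 3.2, the remainder $e=\mathbb Eu_\varepsilon-\sum_{i\le k}\varepsilon^iu_i$ satisfies
$$e=\mathcal J(M^\varepsilon Xe+F_\varepsilon),\qquad\|F_\varepsilon\|_2\le C\varepsilon^{k+1}.$$
Since $\|KM^\varepsilon\|\le\theta$, the assertion follows.

*Part (i).* By (iii) it suffices to estimate $u_\varepsilon-\mathbb Eu_\varepsilon$. Put $r=1/\varepsilon$ and $H=(Kf)\circ\delta_\varepsilon$. Then $\|H\|_{(r)}\le C$, and
$$\|u_\varepsilon-\mathbb Eu_\varepsilon\|_{B_1}=\varepsilon\|\mathcal JVH\|_{B_r}.$$
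Split the kernel of $\mathcal J$ using $\chi_1$, the functions $\chi_{2\ell}-\chi_\ell$ for dyadic $1\le\ell<\ell_*$, and $1-\chi_{\ell_*}$. The first piece is integrable and contributes at most $C$.

Write each other piece as $\mathcal J'=(\mathcal J'\mathcal D_\ell)\Pi_\ell$. For a dyadic piece, the kernel of $\mathcal J'\mathcal D_\ell$ has $L^1$ norm at most $C\ell$. For the last piece it has $L^2$ norm at most $Cr^{1-D/2}$. Therefore
$$\|\mathcal JVH\|_{B_r}\le C+Cr^{-D/2}\sum_{\ell\le\ell_*}\ell\,\|\Pi_\ell VH\|_2 .$$
By (3.6), the $[2]$-norm of the right side is at most $C+C\sum\ell^{1-\beta}$. This is finite because we may take $1<\beta<D/2$.

*Part (ii).* By (2.1), the variable in question is $\varepsilon^{-D/2}\langle K^*g,V^\varepsilon Kf\rangle$. Its bound is Lemma 3.8.

Apply that lemma to $(Kf)\circ\delta_\varepsilon$ and $(K^*g)\circ\delta_\varepsilon$, and let $f_\ell,g_\ell$ be the associated functions. Up to an error which is arbitrarily small in $L^2(\Omega)$, uniformly as $\varepsilon\to0$, we may replace the variable by $r^{-D/2}\langle g_\ell,V_\ell f_\ell\rangle$ with $\ell$ fixed. By the proof of Lemma 3.4, we may also replace $V_\ell$ by $V'$, the sum of finitely many terms of its series.

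The operator $V'$ has finite propagation and a finite range of dependence. Summing over cells gives
$$\operatorname{Var}\langle\psi,V'\varphi\rangle\le C\|\psi\|_4^2\|\varphi\|_4^2 .\tag{3.10}$$
As $\varepsilon\to0$, the operator $K_{\varepsilon\ell}$ converges strongly to the constant matrix $\kappa_0=\langle\kappa,\chi\rangle$. By (3.1), $f_\ell\circ\delta_r$ therefore converges in $L^2$ to $Kf+(K-\kappa_0)T_{\rm hom}Kf$. It is uniformly bounded by (3.4), so it also converges in $L^4$. The same argument applies to $g_\ell\circ\delta_r$.

By (3.10) we may thus replace $f_\ell,g_\ell$ by $\varphi\circ\delta_\varepsilon,\psi\circ\delta_\varepsilon$ with fixed real $\varphi,\psi\in C_c^\infty$. The variable is now $r^{-D/2}$ times a sum of $O(r^D)$ bounded centred cell variables. Their dependency graph has bounded degree, so the cumulants of order $j\ge3$ are $O(r^{D-jD/2})$.

Let $W=V'\mathrm{Id}$, which is a stationary matrix field. Freezing $\varphi$ and $\psi$ on each cell shows that the variance tends to
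$$\iint\operatorname{Cov}\big(\psi(z)\cdot W(0)\varphi(z),\ \psi(z)\cdot W(y)\varphi(z)\big)\,dy\,dz .$$
Each approximation therefore has a centred Gaussian limit. The approximation errors are uniformly small in $L^2(\Omega)$, so the original variable has one too. ∎

**Remark 3.1.** The Gaussian limit is in general not zero. Let $b=\zeta b_0\,\mathrm{Id}$, where $b_0$ is scalar, $|b_0|\le\theta$ and $c_0=\int\operatorname{Cov}(b_0(0),b_0(y))\,dy>0$. The variable in Theorem 1.2(ii) is analytic in $\zeta$, and it is uniformly bounded in $L^2(\Omega)$ for $|\zeta|\le1$. The variance of its linear coefficient tends to $c_0\|K^*g\cdot Kf\|_2^2$, and Cauchy's estimate bounds the rest by $C|\zeta|^2$. So the limit is nondegenerate for small real $\zeta\ne0$ whenever $K^*g\cdot Kf\not\equiv0$.

### Regularity

We now pass from operator estimates on $G$ to local solutions.

**Lemma 3.9.** *Let $b_1,b_2$ be real matrix fields bounded by $\theta$, and put $T^{(i)}=b_i(1-Kb_i)^{-1}$. Let $u\in L^2(B_1)$ be a weak solution of $L_{{\rm Id}-b_1}u=0$. Fix $\varphi\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$, and set*
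$$\psi=(2Xu-b_1Xu)\cdot X\varphi+uL_{\rm Id}\varphi,\qquad H=X\mathcal G\psi-uX\varphi,$$
$$u^*=\mathcal JT^{(2)}H+\mathcal G\psi .$$
*Then $\|u^*\|_{B_1}\le C\|u\|_{B_1}$, and in $B_{1/2}$*
$$L_{{\rm Id}-b_2}u^*=0,\qquad u-u^*=\mathcal J(T^{(1)}-T^{(2)})H .$$
*Moreover, a weak solution $u$ in $B_1^-$ agrees on $B_{1/2}^-$ with a weak solution in $B_{1/2}$ whose norm is at most $C\|u\|_{B_1^-}$.*

*Proof.* Lemmas 2.1 and 2.2 bound $\psi$ and $H$ in $L^2$, and $u^*$ in $L^2(B_1)$. Put $F=\varphi Xu$. Then $L_{\rm Id}(\varphi u)=\operatorname{div}(b_1F)+\psi$, so
$$\varphi u=\mathcal Jb_1F+\mathcal G\psi .$$
Applying $X$ gives $F=Kb_1F+H$, that is, $b_1F=T^{(1)}H$. This proves the formula for $u-u^*$.

Next, $Xu^*=(1-Kb_2)^{-1}H+uX\varphi$. In $B_{1/2}$ we therefore have $b_2Xu^*=T^{(2)}H$ and $\psi=0$. This gives the equation for $u^*$.

For the last assertion take $b_2=b_1$. Extend $\psi$ and $uX\varphi$ by zero to $t>0$, and define $u^*$ as before. It is a solution in $B_{1/2}$. Apply the representation above with the cut-off $\varphi\,\omega(t)$, where $\omega=1$ for $t<-\tau$ and $\omega=0$ for $t>-\tau/2$. All the operators involved are causal, so $u^*=\varphi u$ for $t<-\tau$. Let $\tau\to0$. ∎

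**Lemma 3.10.** *Let $1\le s<D$. There are $\gamma\in(0,1)$ and a dyadic random radius $r_*\ge1$, with $\|r_*\|_{[s]}\le C$, such that the following holds for all dyadic $R\ge r_*$. If $u$ solves one of the equations $L_Au=0$, $L_{\bar A}u=0$ in $B_R$, then some solution $u^*$ of the other equation in $B_{R/2}$ satisfies*
$$\|u-u^*\|_{B_{R/2}}\le CR^{-\gamma}\|u\|_{B_R}.$$

*Proof.* Put $\varepsilon=1/R$. For a sufficiently strong Schwartz norm $|\cdot|_{\mathcal S}$ define
$$e(R)=\sup\{|\langle g,(T^\varepsilon-T_{\rm hom})f\rangle|:\ |f|_{\mathcal S}\le1,\ |g|_{\mathcal S}\le1\}.$$
Expand $f$ and $g$ in Hermite functions $h_\nu$. The norms $\|h_\nu\|_{(1)}$ grow polynomially, while the coefficients decay like a high power of $|\nu|$. By (3.1) and Lemma 3.7,
$$e(R)\le CR^{-1}+e'(R),\qquad\|e'(R)\|_{[2]}\le CR^{-\beta}.$$

Choose $\beta\in(s/2,D/2)$ and $\gamma_1=\min\{1,\beta-s/2\}$. Then $\mathbb P(e'(R)>R^{-\gamma_1})\le2e^{-cR^s}$. Let $r_*$ be the least dyadic number, at least $1$, from which on $e'(R)\le R^{-\gamma_1}$ for all dyadic $R$. A union bound gives $\|r_*\|_{[s]}\le C$.

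Rescale to $B_1$, normalize $\|u\|_{B_1}=1$, and apply Lemma 3.9. It remains to bound
$$\langle\mathcal J^*\psi',(T^\varepsilon-T_{\rm hom})H\rangle$$
for $\psi'$ supported in $B_{1/2}$ with $\|\psi'\|_2\le1$.

The functions $\mathcal J^*\psi'$ and $X\mathcal G\psi$ are convolutions of compactly supported $L^2$ functions with kernels of degree $1-D$. Cut these kernels off smoothly to $\tau\lesssim|z|\lesssim1/\tau$. By Young's inequality the error in $L^2$ is at most
$$C(\tau+\tau^{D/2-1})\le C\tau^{1/2}.$$
The truncated convolutions have Schwartz norm at most $C\tau^{-C}$.

The term $uX\varphi$ is approximated in the same way. Indeed, on the support of $\varphi$ we can write $u=\mathcal JF_1+\mathcal G\psi_1$ with compactly supported $F_1,\psi_1$ bounded in $L^2$, by using a larger cut-off.

The pairing is thus at most $C(\tau^{1/2}+\tau^{-C}e(R))$ for every $\tau\in(0,1)$. Optimizing in $\tau$ proves the lemma. ∎

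**Proof of Theorem 1.1.** It suffices to consider dyadic radii. In this proof we write $\|u\|_r=\|u\|_{B_r}$. By scaling and equivalence of norms, the homogeneous parts $P^{(j)}$ of $P\in\mathcal P_k$ satisfy $\sum_j\|P^{(j)}\|_r\le C\|P\|_r$. Each of them belongs to $\mathcal P_k$.

Fix $\nu\in(1-\gamma,1)$. Let $(E_k)$ be assertion (i), and let $(R_k)$ be the following statement.

*$(R_k)$ For every weak solution $u$ in $B_R$, $R\ge r_*$, there is $P\in\mathcal P_k$ with $\|P\|_R\le C\|u\|_R$ and*
$$\|u-u_P\|_r\le C(r/R)^{k+\nu}\|u\|_R\qquad(r_*\le r\le R).$$

The statement $(E_0)$ holds with $u_P=P$.

*Step 1: $(E_k)$ implies $(R_k)$.* Let $u^*$ be given by Lemma 3.10, and let $P$ be its Taylor polynomial at $0$ of homogeneous degree $k$. Since $L_{\bar A}$ is homogeneous and hypoelliptic, we have $P\in\mathcal P_k$ and
$$\|P\|_R\le C\|u\|_R,\qquad\|u^*-P\|_{\tau R}\le C\tau^{k+1}\|u\|_R\quad(\tau\le1/4).$$
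For $\tau R\ge r_*$, it follows from $(E_k)$ that
$$\|u-u_P\|_{\tau R}\le C(\tau^{k+1}+\tau^{-D/2}R^{-\gamma})\|u\|_R .$$
Fix a small dyadic $\tau$. The right side is then at most $\tau^{k+\nu}\|u\|_R$, provided that $R\ge C_kr_*$.

Repeat the argument with $u-u_P$ on the radii $r_i=\tau^iR$, as long as $r_i\ge C_kr_*$. We obtain polynomials $P_i$ such that
$$\|P_i\|_{r_i}+\Big\|u-\sum_{j<i}u_{P_j}\Big\|_{r_i}\le C\tau^{i(k+\nu)}\|u\|_R .$$
For $r\ge r_i$ we have $\|P_i\|_r\le C(r/r_i)^k\|P_i\|_{r_i}$. Summing geometric series proves $(R_k)$ with $P=\sum P_i$. Intermediate radii, and those between $r_*$ and $C_kr_*$, cost only a constant factor.

*Step 2: $(R_{k-1})$ implies $(E_k)$.* It suffices to treat a basis of the homogeneous elements of degree $k$. Let $P$ be one of them, with $\|P\|_1=1$, and let $2^{j_0}=r_*$. For $j\ge j_0$, Lemma 3.10 gives solutions $v_j$ of (1.1) in $B_{2^j}$ with
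$$\|v_j-P\|_{2^j}\le C2^{j(k-\gamma)}.$$
Applying $(R_{k-1})$ to $v_{j+1}-v_j$ gives $Q_j\in\mathcal P_{k-1}$ with $\|Q_j\|_{2^j}\le C2^{j(k-\gamma)}$ and
$$\|v_{j+1}-v_j-u_{Q_j}\|_r\le Cr^{k-1+\nu}\,2^{j(1-\gamma-\nu)}\qquad(r_*\le r\le2^j).$$
Since $\nu>1-\gamma$, the functions $v_i-\sum_{j_0\le j<i}u_{Q_j}$ converge in $L^2_{\rm loc}$. By Lemma 2.2 their limit $u_P$ is a weak solution on $G$.

On $B_r$ with $r=2^i\ge r_*$ we have
$$u_P-P=(v_i-P)-\sum_{j_0\le j<i}u_{Q_j}+\sum_{j\ge i}(v_{j+1}-v_j-u_{Q_j}).$$
For $j<i$ we also have $\|u_{Q_j}\|_r\le Cr^{k-1}2^{j(1-\gamma)}$. Each of the three terms is therefore at most $Cr^{k-\gamma}$. This proves $(E_k)$, and hence (i) for every $k$.

*Step 3: conclusion.* Apply $(R_{k+1})$ to a solution $u$ in $B_R$, and discard the part $P'$ of $P$ which has degree $k+1$. For $r_*\le r\le R$,
$$\|u_{P'}\|_r\le C\|P'\|_r\le C(r/R)^{k+1}\|u\|_R .$$
This gives (ii) for full balls.

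For a solution in $B_R^-$, first extend it to $B_{R/2}$ by Lemma 3.9, and apply the estimate just proved. Radii $r\ge R/2$ are covered by the bound on $P$. If $R<2r_*$, take $P=0$. This proves (ii).

By (i), the restriction of $P\mapsto u_P$ to $B_r^-$ is injective for large $r$, and $\|u_P\|_{B_R^-}=O(R^k)$. Conversely, let $u$ be a weak solution in $\{t<0\}$ with $\|u\|_{B_R^-}=o(R^{k+1})$. By (ii) there are $P_R\in\mathcal P_k$ such that $u_{P_R}\to u$ in every $L^2(B_r^-)$ as $R\to\infty$. By injectivity and finite dimension, $P_R$ converges to some $P\in\mathcal P_k$, and $u=u_P$. This proves (iii). ∎
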